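\documentclass[10pt, reqno]{article}
\usepackage{geometry}
\usepackage{amsmath, amsthm, amssymb, titlesec}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\titleformat{\section}[block]{\scshape\filcenter}{\thesection.}{3pt}{}
\titleformat{\subsection}[block]{\scshape\filcenter}{\thesubsection.}{3pt}{}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cV}{\mathcal{V}}

\title{\large{\textbf{A PLANARITY THEOREM FOR STABLE SINGULARITIES OF TWO-SPHERES UNDER MEAN CURVATURE FLOW}}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}

\begin{document}
\maketitle

\begin{abstract}
We show that a singularity of the mean curvature flow of an immersed two-sphere in $\R^N$ is either a round sphere or cylinder of multiplicity one, and hence planar, or is unstable under perturbation into one more dimension. We make no assumption on the curvature, the entropy, or the regularity and multiplicity of the tangent flow.
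\end{abstract}

\section{Introduction}

This paper asks which singularities of the mean curvature flow in higher codimension are \textit{planar}, that is, modeled on a hypersurface in an affine subspace. For curves this goes back to Altschuler \cite{Alt91}. In higher dimensions, Naff \cite{Naf22} proved planarity for closed solutions satisfying a pinching condition $|A|^2 < c|H|^2$ of the kind found by Andrews and Baker \cite{AB10}. His estimate has since been extended in \cite{LNZ26}, \cite{Lyn26} and \cite{Rua26}. Colding and Minicozzi \cite{CM20} proved planarity for ancient solutions asymptotic to a cylinder of multiplicity one. As Naff points out, the multiplicity is hard to control, because the flow does not preserve embeddedness.

Some hypothesis is needed even for two-spheres. Calabi's minimal spheres \cite{Cal67} shrink homothetically and span subspaces of arbitrarily large dimension. In place of pinching we use stability, since the stable singularities are the ones a generic flow is expected to meet.

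In codimension one, Colding and Minicozzi \cite{CM12} showed that the entropy-stable shrinkers are the round spheres and cylinders. For embedded surfaces in $\R^3$, tangent flows have multiplicity one \cite{BK23}, and those of genus zero are round \cite{Bre16}. Much less is known in higher codimension. Andrews, Li and Wei \cite{ALW14} treated shrinkers that lie in a sphere. The closest result to ours is in \cite{CM20}: a smooth, closed, stable shrinker of genus $g$, in codimension large relative to its entropy, has entropy and codimension at most $C(1+g)$. That result does not identify the stable shrinkers, even when $g=0$. More recently, S.~Wang \cite{Wan26} proved that the round sphere has the least entropy among shrinking two-spheres, and Q.~Sun \cite{Sun25} proved that every closed curve can be perturbed into two more dimensions so that it shrinks to a round point.

To state our results, recall the Gaussian area and the entropy of an immersed surface $M$:
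\[
F_{y,s}(M) := \frac{1}{4\pi s}\int_M e^{-\frac{|x-y|^2}{4s}}\,d\sigma, \qquad \lambda(M) := \sup_{y,\;s>0}F_{y,s}(M).
\]
Let $M_t \subset \R^N$, $t \in [0,T)$, be a mean curvature flow of immersions of a closed connected surface $M$. Let $(p,T)$ be a singular point, with Gaussian density $\Theta := \lim_{t \to T}F_{p,T-t}(M_t)$.

We call the singularity \textit{transversally unstable} if there is $c>0$ with the following property. For each $\eta \in (0,c]$ there are times $t$ arbitrarily close to $T$ and functions $u$ on $M_t$, with $|\nabla u| \leq \eta$, whose graphs $M' \subset \R^N\times\R$ satisfy
\begin{equation}\label{drop}
F_{(y,z),s}(M') \leq \Theta - c\eta^2 \quad \text{whenever} \quad |y-p| \leq c\sqrt{T-t}, \quad \Big|\frac{s}{T-t}-1\Big| \leq c, \quad z \in \R.
\end{equation}
By Huisken's monotonicity formula, the flow starting from $M'$ then has density at most $\Theta - c\eta^2$ in a parabolic neighborhood of $(p,T)$ whose size, relative to $\sqrt{T-t}$, does not depend on $\eta$.

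\begin{theorem}\label{main}
Suppose the singularity at $(p,T)$ is not transversally unstable.
\begin{enumerate}
\item If $M$ is a two-sphere, then some tangent flow at $(p,T)$ is a round sphere or a round cylinder of multiplicity one in a three-dimensional subspace.
\item For arbitrary $M$, some tangent flow at $(p,T)$ lies in a subspace of dimension at most $7-2\chi(M)$.
\end{enumerate}
Moreover, if no tangent flow is as in (1), respectively (2), and if $\liminf_{t\to T}\operatorname{diam}(M_t)/\sqrt{T-t} < \infty$, then the graphs can be chosen with $\lambda(M') \leq \Theta - c\eta^2$.
\end{theorem}

The theorem covers Type II singularities, and tangent flows that are noncompact, branched or multiply covered. For smooth shrinkers it gives the following classification, which identifies the stable spheres considered in \cite{CM20}. We recall the definition of $F$-stability in Section 2.

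\begin{corollary}\label{stable}
There is a universal constant $N_0$ with the following property. Let $\Sigma \subset \R^N$ be a connected, properly immersed, $F$-stable shrinker of genus zero. Suppose that either $\Sigma$ lies in a proper subspace, or $\Sigma$ is closed and $N \geq N_0$. Then $\Sigma$ is a plane or a round sphere.
\end{corollary}

For closed Type I singularities we can carry the instability back to the initial surface.

\begin{theorem}\label{generic}
Suppose $N \geq N_0$. For a residual set of smooth immersions $S^2 \to \R^N$, if the flow shrinks to a point with $\sup\,(T-t)|A|^2 < \infty$, then it shrinks to a round point.
\end{theorem}

These results fall short of the natural conjecture, which is that a generic two-sphere in high codimension develops only spherical and cylindrical singularities. Outside the setting of Theorem \ref{generic}, our perturbation is made near the singular time and not at time zero. The difficulty is that tangent flows are not known to be unique, so the unstable direction may change from one scale to the next.

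In dimensions three and higher, perturbing the initial data cannot even make the flow smooth at almost every time, no matter how large the codimension.

\begin{proposition}\label{persistent}
Suppose $n \geq 3$ and $N \geq n+2$. There are times $0<t_1<t_2$ and a nonempty open set of closed embedded $n$-dimensional submanifolds of $\R^N$ such that every unit-regular integral Brakke flow starting from one of them is singular at every time in $[t_1,t_2]$.
\end{proposition}

The paper is organized as follows. Section 2 collects notation and standard facts about shrinkers. In Section 3 we classify the branched shrinkers of genus zero that satisfy a sharp Poincar\'e inequality. In Section 4 we show that a failure of this inequality on a tangent flow passes to the flow itself, and we prove Theorem \ref{main}. Section 5 proves Corollary \ref{stable} and Theorem \ref{generic}, and Section 6 proves Proposition \ref{persistent}.

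The proof rests on a connection with the multiplicity of eigenvalues. The coordinate functions on a shrinker are eigenfunctions of the drift Laplacian with eigenvalue $\frac12$. It was observed in \cite{CM20} that a smaller positive eigenvalue produces an instability in any unused direction. On a stable shrinker the coordinates are therefore first eigenfunctions, and we bound their number by the nodal domain method of Cheng \cite{Che76} and Besson \cite{Bes80}. The passage from two nodal domains to mean convexity is modeled on \cite{Bre16}. The dimension bound in Proposition \ref{span} below is attained by the round sphere and by the Veronese projective plane.

\section{Notation and Preliminaries on Shrinkers in Higher Codimension}

We write $d\gamma_{y,s} := \frac{1}{4\pi s}e^{-|x-y|^2/4s}d\sigma$ and $d\gamma := d\gamma_{0,1}$. An entropy bound gives the area bound $|M \cap B_r(y)| \leq C\lambda(M)r^2$. Huisken's formula \cite{Hui90} implies
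\begin{equation}\label{monotone}
F_{y,s}(M_t) \leq F_{y,\,s+t-t'}(M_{t'}) \qquad \text{for } t'<t.
\end{equation}
For the rescaled surfaces $\tilde M_\tau := (M_t - p)/\sqrt{T-t}$, where $\tau = -\log(T-t)$, it reads
\[
\frac{d}{d\tau}F_{0,1}(\tilde M_\tau) = -\int_{\tilde M_\tau}\Big|H + \frac{x^\perp}{2}\Big|^2 d\gamma .
\]
We call a sequence $\tau_j \to \infty$ \textit{good} if the right-hand side tends to zero along it. For any $\tau_j' \to \infty$ there is a good sequence with $\tau_j \in [\tau_j',\tau_j'+1]$.

After passing to a subsequence, the parabolic rescalings of the flow by $e^{\tau_j/2}$ converge to a self-similar Brakke flow, called a tangent flow. Its slice at time $-1$ is the limit of $\tilde M_{\tau_j}$, and it has Gaussian area $\Theta$ \cite{Ilm95}. At a singular point this slice is not a plane of multiplicity one \cite{Whi05}.

A \textit{branched shrinker} is a surface $\Sigma$ with a conformal structure, together with a proper, weakly conformal map $X:\Sigma \to \R^N$ that is harmonic for the metric $e^{-|x|^2/4}dx^2$. We require that $X$ be nonconstant on each component and have quadratic area growth. We allow $\Sigma$ to be disconnected or to cover its image several times. Away from a discrete set, $X$ is an immersion with $H = -\frac12x^\perp$. We let $b(\Sigma)$ denote the rank of the intersection form on $H_1(\Sigma;\Z_2)$. This is zero for a surface of genus zero.

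Let $\cX$ be the space of restrictions to $\Sigma$ of linear functions on $\R^N$. Its dimension is that of the span of $X(\Sigma)$. Each $\ell \in \cX$ satisfies
\begin{equation}\label{eigen}
\cL\ell = -\tfrac12\ell, \qquad \cL := \Delta - \tfrac12\langle x,\nabla\,\cdot\,\rangle .
\end{equation}
In a conformal chart, this equation becomes
\[
\operatorname{div}\big(e^{-|X|^2/4}\nabla \ell\big) + \tfrac14|dX|^2e^{-|X|^2/4}\,\ell = 0,
\]
which has smooth coefficients even at the branch points. We will use two classical facts about such equations \cite{HW53}, \cite{Che76}. First, a solution on a connected surface that vanishes on an open set is identically zero. Second, near a zero, a nontrivial solution is asymptotic to a homogeneous harmonic polynomial of some degree $k \geq 1$, and its zero set divides a small disk into $2k$ sectors of alternating sign. We call $k$ the \textit{order} of the zero.

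For a function $u$ on a surface, we define
\begin{equation}\label{form}
Q_{y,s}(u) := \int|\nabla u|^2\,d\gamma_{y,s} - \frac{1}{2s}\min_{a \in \R}\int(u-a)^2\,d\gamma_{y,s}, \qquad Q := Q_{0,1}.
\end{equation}
A branched shrinker is \textit{transversally stable} if $Q(u) \geq 0$ for all $u \in C_c^\infty(\Sigma)$. By cutting off at infinity, the inequality extends to locally Lipschitz functions with $\int(u^2+|\nabla u|^2)\,d\gamma<\infty$. Points have zero capacity in two dimensions. So if $\Sigma$ is not transversally stable, there is $u \in C_c^\infty(\Sigma)$ with $Q(u)<0$ that vanishes near any prescribed closed discrete set.

Finally, a smooth shrinker is \textit{$F$-stable} if, for each compactly supported normal variation, there is a variation of $(y,s)$ about $(0,1)$ for which the second variation of $F_{y,s}$ is nonnegative. The Jacobi operator
\[
LV := \Delta^\perp V - \tfrac12\nabla^\perp_{x^\top}V + \langle V,A_{ij}\rangle A_{ij} + \tfrac12V
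\]
satisfies $LH = H$ and $Lz^\perp = \frac12z^\perp$ for every $z \in \R^N$. On a closed shrinker, these fields span a space $\cE$ of dimension $N+1$. A closed shrinker is $F$-stable if and only if $L \leq 0$ on the orthogonal complement of $\cE$ in $L^2(d\gamma)$. See \cite{CM12} and \cite{ALW14}.

\section{Nodal Domains of the Coordinate Functions}

Throughout this section, $\Sigma$ is a nonempty, transversally stable branched shrinker. We begin with Courant's argument.

\begin{lemma}[Two nodal domains]\label{courant}
The surface $\Sigma$ is connected, and each nonzero $\ell \in \cX$ has at most two nodal domains.
\end{lemma}
\begin{proof}
If $\Sigma$ were disconnected, the indicator function of a component would have $Q<0$.

Suppose $\ell$ has distinct nodal domains $D_1,D_2,D_3$. The functions $\ell_i := \ell\,\mathbf 1_{D_i}$ are locally Lipschitz. Testing \eqref{eigen} with $\ell_i$ times a cutoff, and letting the cutoff tend to one, gives
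\[
\int|\nabla\ell_i|^2\,d\gamma = \frac12\int\ell_i^2\,d\gamma .
\]
Choose $(a_1,a_2) \neq (0,0)$ so that $v := a_1\ell_1+a_2\ell_2$ has mean zero. Then $Q(v)=0$. Since $Q \geq 0$, the function $v$ is a weak solution of \eqref{eigen}, and hence a smooth one. It vanishes on $D_3$, so it vanishes identically. This is a contradiction.
\end{proof}

\begin{lemma}[Order of vanishing]\label{order}
Every zero of a nonzero $\ell \in \cX$ has order at most $b(\Sigma)+1$.
\end{lemma}
\begin{proof}
Let $q$ be a zero of order $k$. Label the sectors at $q$ in cyclic order as $S_1^+,S_1^-,\dots,S_k^+,S_k^-$, according to the sign of $\ell$. By Lemma \ref{courant}, the sets $\{\ell>0\}$ and $\{\ell<0\}$ are both connected.

For $1 \leq i \leq k-1$, let $\alpha_i$ be a loop that leaves $q$ through $S_i^+$, stays in $\{\ell>0\}$, and returns through $S_{i+1}^+$. Let $\beta_i$ be a loop that leaves $q$ through $S_i^-$, stays in $\{\ell<0\}$, and returns through $S_k^-$. The loops $\alpha_i$ and $\beta_j$ meet only at $q$. They cross there exactly when $S_j^-$ lies between $S_i^+$ and $S_{i+1}^+$, that is, when $i=j$. Thus $\alpha_i\cdot\beta_j = \delta_{ij}$ modulo two, and $b(\Sigma) \geq k-1$.
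\end{proof}

\begin{proposition}[Bound for the span]\label{span}
We have $\dim\cX \leq 2b(\Sigma)+3$.
\end{proposition}
\begin{proof}
Fix $q \in \Sigma$, and let $\cX_k$ consist of the elements of $\cX$ that vanish at $q$ to order at least $k$. Then $\cX_1$ has codimension at most one in $\cX$. For $k \geq 1$, taking the leading term embeds $\cX_k/\cX_{k+1}$ in the two-dimensional space of homogeneous harmonic polynomials of degree $k$. Hence $\cX_k$ has codimension at most $2k-1$. By Lemma \ref{order}, $\cX_k = 0$ for $k = b(\Sigma)+2$.
\end{proof}

In genus zero the same idea determines $\Sigma$ completely. The last part of the proof follows the classification of mean convex shrinkers in \cite{Hui90} and \cite[Section 10]{CM12}. We include it because our surface is not yet known to be embedded.

\begin{proposition}[Classification in genus zero]\label{classify}
If $b(\Sigma)=0$, then $X$ is an embedding onto a plane, a round sphere or a round cylinder.
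\end{proposition}
\begin{proof}
By Lemma \ref{order}, for every $q \in \Sigma$ the map
\begin{equation}\label{jet}
\cX \to \R\times T_q^\ast\Sigma, \qquad \ell \mapsto (\ell(q),d\ell(q))
\end{equation}
is injective. Since $X$ is conformal and nonconstant, $\dim\cX \geq 2$. It follows that $dX(q) \neq 0$, so there are no branch points. If $\dim \cX=2$, then $X$ is a proper local diffeomorphism from a connected surface to a plane, and hence a diffeomorphism.

Otherwise $X$ is an immersion into $\R^3$, and \eqref{jet} shows that $x^\perp$ never vanishes. We may therefore choose a unit normal for which the scalar mean curvature $H$ is positive. With $A$ now scalar-valued, we have the standard identities \cite{CM12}
\[
\cL H = \big(\tfrac12-|A|^2\big)H, \qquad \cL A = \big(\tfrac12-|A|^2\big)A .
\]
Testing the first identity with $\varphi^2/H$, for $\varphi$ compactly supported, gives
\[
\int|A|^2\varphi^2\,d\gamma \leq \int\big(|\nabla\varphi|^2+\tfrac12\varphi^2\big)\,d\gamma .
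\]
In particular, $\int|A|^2d\gamma<\infty$. The tensor $B := A/H$ satisfies $\cL B + 2\nabla_{\nabla\log H}B = 0$. Testing this with $\varphi^2H^2B$ gives
\[
\int\varphi^2H^2|\nabla B|^2\,d\gamma \leq 4\int|\nabla\varphi|^2|A|^2\,d\gamma .
\]
Letting $\varphi \to 1$, we find $\nabla B = 0$. The Codazzi equation now says that $B_{ij}\nabla_kH$ is symmetric in all three indices.

Suppose $B$ has rank two. In an eigenbasis we have $B_{ii}\nabla_kH=0$ for $i \neq k$, so $H$ is constant and $A$ is parallel. A parallel symmetric tensor on a surface of nonzero Gauss curvature is a multiple of the metric. Thus $X$ is a covering of a round sphere, and hence an embedding.

Suppose $B$ has rank one. Its kernel is parallel and is annihilated by $A$, so it is a constant direction in $\R^3$. Hence $\Sigma = \Gamma\times\R$, where $\Gamma$ is a properly immersed shrinking curve with nonzero curvature. Such curves are bounded \cite{AL86}, so $\Gamma$ is closed. Since $x^\perp \neq 0$, the curve winds monotonically around the origin, say $k$ times. A coordinate function in the plane of $\Gamma$ then has $2k$ nodal domains, and Lemma \ref{courant} gives $k=1$. So $\Gamma$ is embedded, and it is a circle by \cite{AL86}.
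\end{proof}

\section{Proof of Theorem \ref{main}}

Fix a good sequence $\tau_j$ and write $M_j := \tilde M_{\tau_j}$. Let $\Lambda := \lambda(M_0)$, which bounds the entropy of every $M_j$. We pass to subsequences without comment.

\subsection{The Limit Surface}

The limit measure of the $M_j$ does not remember how the sheets of $M_j$ are joined, and we need this information in order to apply Section 3. The following construction is essentially due to Ilmanen \cite{Ilm95}.

\begin{proposition}\label{limit}
There are a branched shrinker $X:\Sigma \to \R^N$ and a locally finite set $\cS \subset \R^N$ with the following properties.
\begin{enumerate}
\item The surfaces $M_j$ converge as varifolds to $X(\Sigma)$, counted with multiplicity.
\item We have $b(\Sigma) \leq 2-\chi(M)$.
\item If $u \in C_c^\infty(\Sigma\setminus X^{-1}(\cS))$, then there are smooth functions $u_j$ on $M_j$, with $|u_j|$ and $|\nabla u_j|$ uniformly bounded, such that $Q_{y,s}(u_j) \to Q_{y,s}(u)$ locally uniformly in $(y,s) \in \R^N\times(0,\infty)$.
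\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1: Concentration points.} Since the sequence is good, $\int_{M_j \cap B_R}|H|^2$ is bounded for each $R$. The local Gauss--Bonnet estimate \cite[Section 1]{Ilm95}, applied to the orientation cover if necessary, states that
\[
\int_{M_j\cap B_R}|A|^2 \leq C\int_{M_j\cap B_{2R}}|H|^2 + C(\Lambda,\chi(M)).
\]
So the measures $|A|^2d\sigma$ on $M_j$ converge to a Radon measure $\nu$. Fix a small $\varepsilon = \varepsilon(N,\Lambda)$, and let $\cS$ be the set of atoms of $\nu$ of mass at least $\varepsilon$.

\textit{Step 2: Sheets.} Suppose $\nu(\overline{B_r(x)})<\varepsilon$ and $r(1+|x|)$ is small. We apply Simon's decomposition lemma \cite[Lemma 2.1]{Sim93}, which also holds for immersions. For large $j$, it gives a radius in $(r/4,r/2)$ such that each component of $M_j$ in the concentric ball is a disk of the following kind. Outside finitely many subdisks, whose diameters sum to at most $\varepsilon'r$, the disk is a graph over a plane with Lipschitz constant at most $\varepsilon'$. Here $\varepsilon' \to 0$ as $\varepsilon \to 0$. We call the components that meet $B_{r/100}(x)$ \textit{sheets}. Their number is bounded.

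By the area bound, the exceptional subdisks have total area at most $C\Lambda(\varepsilon'r)^2$. So each sheet converges to an integral varifold with $H=-\frac12x^\perp$ and with area ratios close to one. By Allard's theorem \cite{All72}, this limit is a smooth, nearly flat graph of multiplicity one in $B_{r/10}(x)$, with curvature at most $C/r$. The monotonicity formula shows that the convergence also holds in the Hausdorff sense.

Because the multiplicity is one, the monotonicity formula has a second consequence. In a small ball about a point of the limit, only one component of the approximating sheet can approach that point.

\textit{Step 3: Gluing.} Cover $\R^N\setminus\cS$ by a locally finite family of such balls $B_{r/100}(x)$, and pass to a diagonal subsequence. We identify points of two limit sheets when they are the limit of a sequence of points lying in both approximating sheets. By the last remark in Step 2, the two approximating sheets then coincide near that point. So the identification is made along a subset that is open and closed in the common part of the two balls.

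The result is a smooth surface $\Sigma^\circ$ with a proper shrinking immersion $X:\Sigma^\circ \to \R^N\setminus\cS$. The area bound shows that no mass concentrates on $\cS$. Hence $X(\Sigma^\circ)$, counted with multiplicity, is the varifold limit of the $M_j$.

\textit{Step 4: Comparison maps.} Let $K$ be a precompact open subset of $\Sigma^\circ$. For large $j$, project each approximating sheet to the nearest point of its limit. These projections agree on overlaps, and they define a smooth proper map $\Pi_j:U_j \to K$ on an open subset $U_j$ of $M_j$. A point of a limit sheet that lies outside the images of the exceptional subdisks has exactly one preimage, and it is a regular value. So $\Pi_j$ has degree one modulo two.

Pulling back by $\Pi_j$ and extending by zero therefore gives a map $H^1_c(K;\Z_2) \to H^1(M_j;\Z_2)$ that preserves the cup product pairing. Consequently, the intersection form of $\Sigma^\circ$ has rank at most $\dim H^1(M;\Z_2) = 2-\chi(M)$.

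If $u$ is supported in $K$, set $u_j := u\circ\Pi_j$, extended by zero. On each sheet, $u_j$ is the restriction of a fixed smooth ambient function. So the varifold convergence of the sheets gives the convergence of the Gaussian integrals of $u_j$, $u_j^2$ and $|\nabla u_j|^2$. The total Gaussian areas converge by the entropy bound. This proves (3).

\textit{Step 5: Filling in the punctures.} Let $q \in \cS$. Since $\nu(B_r(q)\setminus\{q\}) \to 0$ as $r \to 0$, Step 2 applies near $q$ at scales comparable to $|x-q|$. The dilations of $\Sigma^\circ$ about $q$ therefore subconverge smoothly away from the origin. Their limits are cones, by the monotonicity formula. It follows that $|x-q|$ has no critical points near $q$, and that the part of $\Sigma^\circ$ in a small ball about $q$ is a finite union of annuli.

By the area bound and a logarithmic cutoff, the end of each annulus at $q$ has zero capacity. So each annulus is conformally a punctured disk. On it, $X$ is a bounded conformal harmonic map of finite energy, and it extends smoothly across the puncture \cite{SU81}. Adding these points gives $\Sigma$ and proves (1). Any loop in $\Sigma$ can be moved off the added points, so (2) follows from Step 4.
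\end{proof}

\subsection{The Gaussian Area of a Graph}

\begin{lemma}\label{graph}
Let $M \subset \R^N$ be an immersed surface, let $|u| \leq 1$ and $|\nabla u| \leq 1$, and let $0<\eta \leq 1$. Let $M^\eta \subset \R^{N+1}$ be the graph of $\eta u$. Then for all $y$, $z$ and $s$,
\begin{equation}\label{crude}
F_{(y,z),s}(M^\eta) \leq (1+\eta^2)F_{y,s}(M).
\end{equation}
If $s \geq \frac12$, then also
\begin{equation}\label{fine}
F_{(y,z),s}(M^\eta) \leq F_{y,s}(M) + \frac{\eta^2}{2}Q_{y,s}(u) + C\lambda(M)\eta^4 .
\end{equation}
\end{lemma}
\begin{proof}
We have
\[
F_{(y,z),s}(M^\eta) = \int_M\sqrt{1+\eta^2|\nabla u|^2}\;e^{-\frac{(\eta u-z)^2}{4s}}\,d\gamma_{y,s},
\]
which gives \eqref{crude}. The integrand increases when $z$ moves toward the interval $[-\eta,\eta]$, so we may assume $|z| \leq \eta$. For $s \geq \frac12$ the integrand is then at most
\[
1+\frac{\eta^2}{2}|\nabla u|^2 - \frac{(\eta u-z)^2}{4s} + C\eta^4 .
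\]
Integrating and using \eqref{form} gives \eqref{fine}.
\end{proof}

\begin{lemma}\label{center}
The limit shrinker satisfies $F_{y,s}(\Sigma) \leq \Theta$ for all $(y,s)$. If $\Sigma$ is compact, then
\[
F_{y,s+1}(\sqrt2\,\Sigma)<\Theta \qquad \text{for all } s \geq 0 \text{ with } (y,s) \neq (0,1).
\]
\end{lemma}
\begin{proof}
Apply Huisken's formula to the flow $\sqrt{-t}\,\Sigma$, centered at the space-time point $(y,s-1)$. The function $t \mapsto F_{y,s-1-t}(\sqrt{-t}\,\Sigma)$ is nonincreasing and tends to $\Theta$ as $t \to -\infty$. Taking $t=-1$ gives the first claim.

If the value at $t=-2$ equals $\Theta$, then for $t \leq -2$ the flow is self-similar about both $(0,0)$ and $(y,s-1)$. Comparing the two expressions for $H$, we get $(s-1)x^\perp = -\sqrt{-t}\,y^\perp$ on $\Sigma$ for all $t \leq -2$. Hence $y^\perp \equiv 0$ and $(s-1)x^\perp \equiv 0$. On a compact surface this forces $y=0$ and $s=1$.
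\end{proof}

\subsection{Concluding Argument}

Suppose first that $\Sigma$ is transversally stable. Propositions \ref{span} and \ref{limit} show that the tangent flow spans a subspace of dimension at most $2(2-\chi(M))+3 = 7-2\chi(M)$. If $M$ is a sphere, then $b(\Sigma)=0$. By Proposition \ref{classify}, the tangent flow is then a plane, sphere or cylinder of multiplicity one. The plane is excluded because $(p,T)$ is singular. So in this case conclusion (1), respectively (2), of the theorem holds.

Now suppose $\Sigma$ is not transversally stable. Choose $u \in C_c^\infty(\Sigma\setminus X^{-1}(\cS))$ with $Q(u)<0$, and let $u_j$ be as in Proposition \ref{limit}. After multiplying by a constant, we may assume $|u_j| \leq 1$ and $|\nabla u_j| \leq 1$. There are $c>0$ and a compact neighborhood $U \subset \{s \geq \frac12\}$ of $(0,1)$ such that, for large $j$,
\[
Q_{y,s}(u_j) \leq -6c \quad \text{and} \quad F_{y,s}(M_j) \leq \Theta+o(1) \qquad \text{on } U.
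\]
The second bound follows from Lemma \ref{center}. Let $M_j^\eta$ be the graph of $\eta u_j$. For $\eta$ small, and $j$ large depending on $\eta$, inequality \eqref{fine} gives
\begin{equation}\label{near}
F_{(y,z),s}(M_j^\eta) \leq \Theta - c\eta^2 \qquad \text{for } (y,s) \in U,\; z \in \R.
\end{equation}
Scaling back and decreasing $c$, we obtain \eqref{drop}. So the singularity is transversally unstable. This proves the first part of the theorem.

For the last assertion, note that $M_t$ always meets the closed ball of radius $2\sqrt{T-t}$ about $p$. The diameter hypothesis therefore gives $\tau_j' \to \infty$ and $D<\infty$ with $\tilde M_{\tau'_j} \subset B_D$. Since the flow stays inside any ball that contains it, we can choose the good sequence with $M_j \subset B_{2D}$. Then $\Sigma$ is compact. By hypothesis, it is not transversally stable.

We claim there is $c'>0$ such that, for large $j$,
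\begin{equation}\label{far}
F_{y,s}(M_j) \leq \Theta - c' \qquad \text{for } (y,s) \notin U.
\end{equation}
The surfaces $M_j$ have bounded area and lie in $B_{2D}$. So $F_{y,s}(M_j) \leq \frac12$ once $|y|$ or $s$ exceeds some $R$. For $|y| \leq R$ and $s \leq R$, we use \eqref{monotone} to bound $F_{y,s}(M_j)$ by the $F_{y,s+1}$ area of the rescaled flow at time $-2$. This converges to $F_{y,s+1}(\sqrt2\,\Sigma)$, uniformly for $|y| \leq R$ and $0 \leq s \leq R$. Lemma \ref{center} now gives \eqref{far}.

Combining \eqref{crude}, \eqref{near} and \eqref{far}, we get $\lambda(M_j^\eta) \leq \Theta-c\eta^2$ for $\eta$ small and $j$ large. This completes the proof of Theorem \ref{main}. \qed

\section{Stable Shrinkers and Generic Extinction}

\subsection{Proof of Corollary \ref{stable}}

A properly immersed shrinker has quadratic area growth \cite{DX13}, so Section 3 applies.

Suppose first that $\Sigma$ is orthogonal to a unit vector $e$. If $Q(u)<0$ for some $u \in C_c^\infty(\Sigma)$, consider the variation $ue$. Lemmas \ref{graph} and \ref{center} show that its second variation is negative for every variation of the center and scale. So $\Sigma$ is transversally stable, and Proposition \ref{classify} applies. The cylinder is not $F$-stable \cite{CM12}, which leaves the plane and the sphere.

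It remains to rule out a closed $F$-stable $\Sigma$ that spans $\R^N$, when $N$ is large. By \cite{CM20}, a two-dimensional shrinker spans a subspace of dimension at most $C\lambda(\Sigma)$, where $C$ is universal. Thus $N \leq CF_{0,1}(\Sigma)$. Hersch's argument \cite{Her70} provides a conformal diffeomorphism $\phi:\Sigma \to S^2 \subset \R^3$ with $\int\phi\,d\gamma=0$. It satisfies
\[
\int|\nabla\phi|^2\,d\gamma \leq \frac{1}{4\pi}\int|\nabla\phi|^2\,d\sigma = 2, \qquad \int|\phi|^2\,d\gamma = F_{0,1}(\Sigma).
\]
So the first positive eigenvalue $\mu$ of $-\cL$ is at most $2C/N$.

Now normalize $d\gamma$ to have total mass one. Let $u$ be a corresponding eigenfunction with $\|u\|=1$. Let $P$ denote the projection onto the tangent plane, and let $z_1,\dots,z_N$ be an orthonormal eigenbasis of $\int P\,d\gamma$. The eigenvalues $p_a$ are nonnegative and sum to $2$. Since $Lz_a^\perp = \frac12z_a^\perp$,
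\[
\sum_a\int\langle uz_a^\perp,L(uz_a^\perp)\rangle\,d\gamma = \sum_a\int\big(\tfrac12u^2-|\nabla u|^2\big)|z_a^\perp|^2\,d\gamma = (N-2)\big(\tfrac12-\mu\big).
\]
Stability gives $\int\langle V,LV\rangle\,d\gamma \leq \|\Pi_\cE V\|^2$ for every normal field $V$, where $\Pi_\cE$ is the orthogonal projection onto $\cE$. So the left-hand side is at most
\[
\sum_E\Big|\int uE\,d\gamma\Big|^2,
\]
where $E$ runs over the orthonormal basis of $\cE$ formed by $H/\|H\|$ and the fields $z_a^\perp/\sqrt{1-p_a}$.

Each term of this sum is at most one, and at most three of the $p_a$ exceed $\frac12$. If $p_a \leq \frac12$, then, since $u$ has mean zero, the corresponding term is at most
\[
2\Big|\int uz_a^\top\,d\gamma\Big|^2 \leq 2p_a .
\]
Altogether, $(N-2)(\frac12-\mu) \leq 1+3+4 = 8$. Since $\mu \leq 2C/N$, this is impossible for $N$ large. \qed

\subsection{Proof of Theorem \ref{generic}}

We use a stable manifold argument in the spirit of \cite{CM19}. Suppose the flow shrinks to a point $p$ with $(T-t)|A|^2$ bounded. The rescaled surfaces are then bounded and have bounded curvature, so they subconverge smoothly to a closed immersed shrinker $\Sigma$ of genus zero. By Simon's theorem \cite{Sim83}, applied to normal graphs over $\Sigma$ as in \cite{Sch14}, the whole family converges.

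Suppose $\Sigma$ is not a round sphere. By Corollary \ref{stable}, the sum $E_+$ of the positive eigenspaces of $L$ has dimension at least $N+2$. Let $\Pi$ be the orthogonal projection onto $E_+$ in $L^2(d\gamma)$.

\begin{lemma}\label{cone}
There is $\delta = \delta(\Sigma)>0$ with the following property. Suppose two solutions of the rescaled flow are normal graphs of $v^0$ and $v^1$ over $\Sigma$ for all $\tau \geq \tau_0$, with $C^6$ norms at most $\delta$. Then $w := v^1-v^0$ satisfies
\[
\|\Pi w(\tau_0)\| \leq \|(1-\Pi)w(\tau_0)\|.
\]
\end{lemma}
\begin{proof}
The difference $w$ solves a linear parabolic system whose coefficients are $C\delta$-close in $C^2$ to those of $\partial_\tau - L$. By the energy estimate, the solution operator over a unit time interval is $C\delta$-close to $e^L$ in the operator norm on $L^2(d\gamma)$.

The operator $e^L$ expands $E_+$ by a definite factor and does not expand its complement. So for small $\delta$, the inequality $\|\Pi w\|>\|(1-\Pi)w\|$ persists from each time $\tau$ to $\tau+1$, and $\|\Pi w\|$ grows by a definite factor. If the inequality held at $\tau_0$, then $w$ would be unbounded.
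\end{proof}

Fix $\Sigma$ and an integer $\tau_0$. A \textit{marked solution} consists of the following data: an initial immersion $f$, its extinction point $(p,T)$ with $T>e^{-\tau_0}$, and a representation of its rescaled flow for $\tau \geq \tau_0$ as a normal graph over $\Sigma$ with $C^6$ norm at most $\delta$. With the $C^3$ topology on $f$ and on the parametrization of the graph at time $\tau_0$, the marked solutions form a separable metric space.

The space of closed shrinkers is also separable. So countably many pairs $(\Sigma,\tau_0)$ account for all the flows that we wish to exclude. By the Lindel\"of property, it suffices to show that each marked solution has a neighborhood whose set $\mathcal B$ of initial immersions is nowhere dense.

Near a marked solution, the graph function $v(\tau_0) \in L^2(d\gamma)$ is a $C^1$ function $G(f,p,T)$. Up to a bundle isomorphism, its differential in $f$ is the solution operator of the linearized flow over a compact time interval. This operator has dense range, by backward uniqueness for the adjoint system \cite{LM60}. We can therefore choose a space $\cV$ of smooth variations of $f$, with $\dim\cV = N+2$, that the differential maps injectively into the cone $\{\|\Pi v\| \geq 2\|(1-\Pi)v\|\}$.

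For two marked solutions in a small neighborhood and any $h \in \cV$, we claim that
\begin{equation}\label{lipschitz}
\|h\|_{C^3} \leq C\big(\|f^1-f^0-h\|_{C^3}+|p^1-p^0|+|T^1-T^0|\big).
\end{equation}
Indeed, if this fails with $C$ large, then the difference of the two values of $G$ is $dG(h)$ up to a small multiple of $\|h\|_{C^3}$. That contradicts Lemma \ref{cone}.

To each $f$ in the closure of $\mathcal B$, assign a limit $(p,T)$ of the extinction points of approximating solutions. Inequality \eqref{lipschitz} passes to the limit. If $f^1-f^0 \in \cV$, we may take $h = f^1-f^0$. This shows that the closure of $\mathcal B$ meets each translate of $\cV$ in a Lipschitz image of a subset of $\R^{N+1}$. Since $\dim\cV=N+2$, the closure has empty interior. \qed

\section{Higher Dimensions}

We finish with the proof of Proposition \ref{persistent}. The obstruction is that $\R P^2$ is not a boundary. Obstructions of this kind are used for area-minimizing currents in \cite{Liu22}.

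Write points of $\R^N$ as $x=(x',x'')$ with $x' \in \R^{n-1}$, and define $\pi(x) := x'/|x'| \in S^{n-2}$ when $x' \neq 0$. Let $P \subset B_{1/4} \subset \R^4$ be an embedded projective plane. Choose a smooth function $h:S^{n-2} \to [0,1]$ that equals one near the north pole and zero near the south pole. Set $r_\varepsilon := \varepsilon+(1-\varepsilon)h$, and let
\[
M^\varepsilon := \Big\{\big((1+r_\varepsilon(\omega)y_0)\,\omega,\; r_\varepsilon(\omega)y_1,\; r_\varepsilon(\omega)y_2,\; r_\varepsilon(\omega)y_3\big) : y \in P,\ \omega \in S^{n-2}\Big\} \subset \R^{n+2} \subset \R^N .
\]
This is an embedded copy of $P\times S^{n-2}$ whose area is bounded independently of $\varepsilon$. Over a fixed neighborhood of the north pole it does not depend on $\varepsilon$. Over a fixed neighborhood of the south pole it has area $O(\varepsilon^2)$.

We choose $t_2$ small, then set $t_1 := t_2/2$, and then choose $\varepsilon$ small. Finally, we take any initial submanifold $M_0$ sufficiently $C^2$-close to $M^\varepsilon$. Consider a unit-regular integral Brakke flow starting from $M_0$. For $t \in [t_1,t_2]$, let $M_t$ be the time slice of its support. We make three observations.

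First, by comparison with shrinking spheres, $M_t$ lies within distance $\sqrt{2nt}$ of $M_0$. So $M_t$ is compact and contained in $\{|x'| \geq \frac12\}$, where $\pi$ is smooth.

Second, by local regularity and pseudolocality \cite{Whi05}, \cite{INS19}, the flow is smooth and $C^1$-close to $M_0$ near the fiber over the north pole. The north pole is therefore a regular value of $\pi|_{M_t}$, with fiber diffeomorphic to $P$.

Third, suppose $|x'| \geq \frac12$ and $\pi(x)$ is the south pole. The $n$-dimensional Gaussian area of $M_0$ with center $x$ and scale $t$ is at most
\[
C\varepsilon^2t_1^{-n/2}+Ct^{-n/2}e^{-c/t}<1 .
\]
Every point of the support has Gaussian density at least one, so $x \notin M_t$ by the monotonicity formula. The fiber over the south pole is therefore empty.

If every point of $M_t$ were regular, then $M_t$ would be a closed manifold. The regular fibers of a smooth map from a closed manifold to a connected manifold are all cobordant, so $P$ would be a boundary. This is impossible because $\chi(P)$ is odd. \qed

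\end{document}
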